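\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Bernstein inequality in high dimensions]{On the sharp dimension-free constant in the frequency localized Bernstein inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the $L^q$ decay of the fractional heat flow $e^{-t|\nabla|^\alpha}$, $0<\alpha\le2$, on functions whose Fourier transform vanishes on the unit ball. For $2\le q<\infty$ we prove that the best rate valid in all dimensions is exactly $(q-1)^{-\alpha/2}$. The proof uses H\"ormander's $\db$ method to show that certain dual Bergman norms are log-convex. For $1<q<2$ we prove that the best rate lies between two negative powers of the dimension, and that no dimension-free rate exists even on thin annuli. The same construction disproves the heat smoothing conjecture of Mendel and Naor for $1<q<2$.
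\end{abstract}
\maketitle

\section{Introduction}

How fast does the fractional heat flow dissipate the $L^q$ norm of a function with no low frequencies? We write $\hat f(\xi)=\int_{\R^d}f(x)e^{-ix\cdot\xi}dx$, and for $0<\alpha\le2$ we let $|\nabla|^\alpha$ be the Fourier multiplier $|\xi|^\alpha$. For $\sigma>0$ and $1\le q\le\infty$, let $X^q_\sigma$ be the space of complex $f\in L^q(\R^d)$ such that $\hat f=0$ on $\{|\xi|<\sigma\}$. Define $\lambda=\lambda(d,\alpha,q)$ to be the largest number for which
\begin{equation}\label{heat}
\|e^{-t|\nabla|^\alpha}f\|_q\le e^{-\lambda\sigma^\alpha t}\|f\|_q,\qquad t\ge0,\quad f\in X^q_\sigma .
\end{equation}
By scaling, $\lambda$ does not depend on $\sigma$, and Plancherel's theorem gives $\lambda(d,\alpha,2)=1$. For $1<q<\infty$, \eqref{heat} is the integrated form of the Bernstein-type inequality
\begin{equation}\label{bern}
\Re\int_{\R^d}(|\nabla|^\alpha f)\,|f|^{q-2}\bar f\,dx\ge\lambda\sigma^\alpha\|f\|_q^q ,
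\end{equation}
a basic tool in the Besov space theory of dissipative fluid equations.

For spectrum in an annulus, \eqref{bern} with some positive constant is due to Danchin \cite{Dan1,Dan2} and Planchon \cite{Pl} when $\alpha=2$. The fractional case was taken up by Wu \cite{Wu} and proved for $q>2$ by Chen, Miao and Zhang \cite{CMZ}. Li \cite[Theorem 1.1]{Li} proved the heat flow form for $0<\alpha<2$ and all $1\le q\le\infty$, with an unspecified constant $c(d,\alpha)$. For $\alpha=2$ he stated it with the rate $\tilde c\,(q-1)/q^2$, where $\tilde c$ is absolute (see Remark \ref{rem:Li}). Li and Sire \cite{LS} later gave counterexamples for $\alpha>2$ and periodic versions with dimension-dependent constants. To our knowledge, no dimension-free lower bound for $\lambda$ has been established for any $q\ne2$.

We determine the best dimension-free constant for all $0<\alpha\le2$ and $1<q<\infty$. The answer is not symmetric under duality of exponents.

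\begin{thm}[Sharp dimension-free heat flow estimate]\label{thm1}
Let $0<\alpha\le2$ and $2\le q<\infty$. For every $d\ge1$ and $f\in X^q_\sigma$,
\begin{equation}\label{main}
\|e^{-t|\nabla|^\alpha}f\|_q\le\exp\Bigl(-\frac{\sigma^\alpha t}{(q-1)^{\alpha/2}}\Bigr)\|f\|_q,\qquad t\ge0 .
\end{equation}
The constant is optimal: $\lim_{d\to\infty}\lambda(d,\alpha,q)=(q-1)^{-\alpha/2}$.
\end{thm}

\begin{thm}[Power loss for $q<2$]\label{thm2}
Let $0<\alpha\le2$ and $1<q<2$, and put $\beta_q=\frac2\pi\arcsin(\frac2q-1)$.

\textup{(i)} There is $\gamma_q>0$, depending only on $q$, such that for every $d\ge1$,
\begin{equation}\label{power}
\Bigl(\frac{q-1}{36}\,d^{-\beta_q}\Bigr)^{\alpha/2}\le\lambda(d,\alpha,q)\le16\,d^{-\alpha\gamma_q/2}.
\end{equation}

\textup{(ii)} For all $T,\eps>0$ there are a dimension $d$ and a real Schwartz function $f\neq0$ on $\R^d$, with spectrum in $\{1\le|\xi|\le1+\eps\}$, such that $\|e^{-T|\nabla|^\alpha}f\|_q\ge\frac13\|f\|_q$.
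\end{thm}

We also make Li's constant $c(d,\alpha)$ explicit, with the correct dependence on $d$.

\begin{thm}[Estimate uniform in $q$]\label{thm3}
Let $0<\alpha<2$ and $d\ge1$. Then
\[
\lambda(d,\alpha,q)\ge\frac{(2d)^{-\alpha/2}}{2\,\Gamma(1-\alpha/2)}\quad(1\le q\le\infty),\qquad
\lambda(d,\alpha,\infty)\le Cd^{-\alpha/2},
\]
where $C$ is an absolute constant.
\end{thm}

\begin{rem}\label{rem:Li}
The Littlewood--Paley piece $P_Nf$ of \cite{Li} lies in $X^q_{\pi N}$. The dimension-free estimate stated there for $\alpha=2$ is derived by interpolating between $L^2$ and $L^1$ or $L^\infty$ on the range of $P_N$. The Riesz--Thorin theorem does not apply to such a subspace; the analogous difficulty on the torus is pointed out in \cite[Section 4]{LS}. Theorem \ref{thm1} shows that the estimate is true for $q\ge2$, with $\tilde c=\pi^2$. Theorem \ref{thm2}(ii) shows that it is false for every $1<q<2$. Indeed, if the cutoff defining $P_N$ has a fixed radial profile and $\eps$ is small, a dilate of that example lies in the range of $P_N$.
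\end{rem}

\begin{rem}
We do not determine the exact power of $d$ for $q<2$, and our $\gamma_q$ is not explicit. The optimality in Theorems \ref{thm1} and \ref{thm3} refers to $X^q_\sigma$; we do not claim it for a fixed annulus.
\end{rem}

Differentiating at $t=0$ gives the Bernstein inequality.

\begin{cor}\label{cor1}
Let $0<\alpha\le2$ and $2\le q<\infty$. If $f\in X^q_\sigma$ and $|\nabla|^\alpha f\in L^q$, then
\[
\Re\int_{\R^d}(|\nabla|^\alpha f)\,|f|^{q-2}\bar f\,dx\ge\frac{\sigma^\alpha}{(q-1)^{\alpha/2}}\|f\|_q^q ,
\]
and no larger constant works in all dimensions. For $1<q<2$ the best constant obeys \eqref{power}.
\end{cor}

We describe the ideas and their sources. For Theorem \ref{thm1} we regard $f$ as a functional on a family of $L^p$ spaces of entire functions, where $p=q/(q-1)\le2$ and the weights solve the heat equation in $\Im z$. The logarithm of its norm turns out to be convex in time. The spectral gap controls the slope at infinity, where dimensional constants disappear, and convexity carries this information back to time zero. This scheme comes from Berndtsson \cite{B} and Berndtsson--Lempert \cite{BL}, and the use of $|F|^{p-2}$ as a weight comes from Berndtsson--P\u aun \cite{BP}. Our weights are not jointly log-concave in space and time, so their theorems do not apply. We compensate by keeping the gradient term of the Bochner--Kodaira identity, much as the Hessian term is used for the (B) conjecture in \cite{CFM}.

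The examples for $q<2$ rest on the fact, going back to Rosenthal \cite{Ro}, that the $L^q$ norm of a sum of independent centered variables is controlled by the $L^q+L^2$ norm of the summands. In the far tail of a Gaussian, functions from any prescribed spectral band are dense in the limiting $L^q+L^2$ norm. We amplify the resulting gain by composition, using an error reduction of the kind familiar from query complexity \cite{Sh}. The lower bound in \eqref{power} adapts the complex-time method of \cite{MN,EI}.

The results have periodic and discrete consequences.

\begin{cor}[Periodic case]\label{cor2}
The estimate \eqref{main} and the inequality of Corollary \ref{cor1} hold on $\T^d=(\R/2\pi\mathbb Z)^d$ for $2\le q<\infty$ and functions with $\hat f(k)=0$ for $|k|<\sigma$.
\end{cor}

On $\{-1,1\}^n$, let $Q_t$ multiply Walsh functions of degree $j$ by $e^{-tj}$. The $k$-th tail space is spanned by the Walsh functions of degree at least $k$. The heat smoothing conjecture of Mendel and Naor \cite[Remark 5.5]{MN} predicts, in its scalar case, that $\|Q_tf\|_q\le C_qe^{-c_qkt}\|f\|_q$ on this space for $1<q<\infty$. Heilman, Mossel and Oleszkiewicz \cite{HMO} proved this for $k=1$, by an argument that also gives dimension-free bounds for mean zero functions on $\T^d$, and for $\{-1,0,1\}$-valued $f$. See \cite{EI} for further partial results and \cite{JLZZ} for a recent discussion.

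\begin{cor}[Failure of heat smoothing]\label{cor3}
Let $1<q<2$ and $T>0$. There are $n$, $k$ and a real $f\ne0$ in the $k$-th tail space of $\{-1,1\}^n$ with $\|Q_{T/k}f\|_q\ge\frac12\|f\|_q$. Hence the conjecture fails for every $1<q<2$.
\end{cor}

We make no claim about the cube for $q>2$.

\subsubsection*{Notations}
Throughout, $1/p+1/q=1$, and $h_t$ is the kernel of $e^{t\Delta}$. The spectrum of $f$ is the support of $\hat f$. Tori carry their Haar probability measure, $\E$ is the integral, and $\cE(u)=\E|\nabla u|^2$. On $\C^d$ we write $z=x+iy$, $\partial_j=\partial/\partial z_j$ and $\db_j=\partial/\partial\bar z_j$. Subscripts on $\Phi$, $a$, $\psi$ and their combinations denote derivatives in $y$ when they are $j$ or $k$, and repeated indices are summed.

\section{Proof of main theorems}

We use three standard facts.

First, there are probability measures $\nu_t$ on $[0,\infty)$ with $\int e^{-sx}d\nu_t(s)=e^{-tx^{\alpha/2}}$. Therefore
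\begin{equation}\label{sub}
e^{-t|\nabla|^\alpha}=\int e^{s\Delta}d\nu_t(s),\qquad\lambda(d,\alpha,q)\ge\lambda(d,2,q)^{\alpha/2}.
\end{equation}

Second, if $1<s\le2$ and $F\in L^s(\R^d)$ has compact spectrum, then
\begin{equation}\label{diss}
-\Re\int|F|^{s-2}\bar F\Delta F\,dx\ge(s-1)\int|F|^{s-2}|\nabla F|^2dx .
\end{equation}
To see this, integrate by parts with $(|F|^2+\eps)^{s/2-1}$ in place of $|F|^{s-2}$ and let $\eps\to0$. For $q<\infty$, functions with compact spectrum are dense in $X^q_\sigma$.

Third, let $q<\infty$, let $v$ be a trigonometric polynomial, and let $\phi\neq0$ be a Schwartz function with compact spectrum. Then $f_\delta(x)=v(x)\phi(\delta x)$ has spectrum within $O(\delta)$ of that of $v$, and
\begin{equation}\label{transfer}
\lim_{\delta\to0}\frac{\|e^{-t|\nabla|^\alpha}f_\delta\|_{L^q(\R^d)}}{\|f_\delta\|_{L^q(\R^d)}}=\frac{\|e^{-t|\nabla|^\alpha}v\|_{L^q(\T^d)}}{\|v\|_{L^q(\T^d)}} .
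\end{equation}
By Fej\'er summation, \eqref{heat} therefore holds on $\T^d$ with the same $\lambda$.

\subsection{The case $q\ge2$}
Fix $1<p\le2$ and $L>0$. On $\R^d$ put
\[
m_0(y)=\prod_{j=1}^d\frac L\pi\operatorname{sech}(Ly_j),\qquad m_T=h_T*m_0 .
\]
Each $m_T$ is an even probability density, and it is log-concave by Pr\'ekopa's theorem. The bounds $|\partial_y^\beta m_0|\le C_\beta m_0$ pass to $m_T$. Hence all derivatives of $\log m_T$ of positive order, in $y$ and $T$, are bounded. In particular the norms
\[
\|F\|_{(T)}=\Bigl(\int_{\R^d}\psi_F(y)\,m_T(y)\,dy\Bigr)^{1/p},\qquad\psi_F(y)=\int_{\R^d}|F(x+iy)|^pdx,
\]
are equivalent. Let $\cA$ be the space of entire functions for which they are finite. It is a closed subspace of an $L^p$ space, hence reflexive.

For $F\in\cA$ the mean value inequality shows that $F$ is bounded where $y$ is bounded, and that
\begin{equation}\label{mean}
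\psi_F(y)\le C_d\int_{|y'-y|\le1}\psi_F(y')\,dy' .
\end{equation}
Thus $w\mapsto F(\cdot+w)$ is a holomorphic map into $L^p(\R^d)$, and $\psi_F$ is convex. Since $m_0$ is even,
\begin{equation}\label{trace}
\|F\|_{L^p(\R^d)}\le\|F\|_{(0)} .
\end{equation}

Let $\rho=|F|^p$, where $F\in\cA$ is nonzero. We claim that, as distributions,
\begin{equation}\label{levi}
\partial_j\db_k\rho=\tfrac{p^2}4|F|^{p-2}\partial_jF\,\overline{\partial_kF},\qquad\text{and}\qquad\int_{\C^d}|F|^{p-2}|\partial F|^2m_T<\infty .
\end{equation}
Indeed,
\[
\partial_j\db_k(|F|^2+\eps)^{p/2}=\tfrac p2(|F|^2+\eps)^{p/2-2}\bigl(\tfrac p2|F|^2+\eps\bigr)\partial_jF\,\overline{\partial_kF}.
\]
Test the trace of this identity against $m_T$ times a cutoff. Fatou's lemma gives the integrability, and dominated convergence then gives the formula.

The following lemma is the main step.

\begin{lem}\label{lem:H}
Fix $T>0$ and write $m=m_T$, $a=\partial_T\log m_T$ and $\dot a=\partial_Ta$. For every nonzero $F\in\cA$ there is $G\in\cA$ such that
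\begin{equation}\label{key}
\int_{\C^d}|aF-G|^2|F|^{p-2}m\le-\int_{\C^d}\dot a\,|F|^pm .
\end{equation}
\end{lem}

\begin{proof}
Write $m=e^{-\Phi}$, with $\Phi$ convex. The heat equation gives $a=|\nabla\Phi|^2-\Delta\Phi$ and $\partial_T\Phi=-a$. Hence
\begin{equation}\label{aid}
a_j=2\Phi_{jk}\Phi_k-\Phi_{jkk},\qquad\dot a=\Delta a-2\Phi_ja_j .
\end{equation}
Since $p\le2$, the function $\varphi=(1-\frac p2)\log(|F|^2+\eps)$ is smooth and plurisubharmonic. We work in $L^2(\C^d,e^{-\varphi-\Phi})$, where the formal adjoint of $\db_k$ is $-\delta_k$ with
\[
\delta_k=D_k+\tfrac i2\Phi_k,\qquad D_k=\partial_k-\partial_k\varphi .
\]
The Bochner--Kodaira identity \cite[\S4.2]{Ho} states that, for $(0,1)$-forms $\theta$ with $C_c^\infty$ coefficients,
\[
\|\db\theta\|^2+\|\db^*\theta\|^2=\int\partial_j\db_k(\varphi+\Phi)\,\theta_j\bar\theta_k\,e^{-\varphi-\Phi}+\sum_{j,k}\|\db_k\theta_j\|^2 .
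\]
The integrand on the right is at least $\frac14\Phi_{jk}\theta_j\bar\theta_ke^{-\varphi-\Phi}$.

Put $\zeta_k=\frac i2\Phi_kF-D_kF$. We have
\[
\delta_k(\Phi_{jk}F)=-\tfrac i2\Phi_{jkk}F+\Phi_{jk}\bigl(D_kF+\tfrac i2\Phi_kF\bigr),
\]
so \eqref{aid} yields
\[
\db_j(aF)=\tfrac i2a_jF=\Phi_{jk}\zeta_k+\delta_k(\Phi_{jk}F).
\]
Pair this with $\theta$, move $\delta_k$ onto $\theta$, and apply Cauchy--Schwarz. We obtain
\begin{gather*}
|\langle\db(aF),\theta\rangle|^2\le M_\eps\bigl(\|\db\theta\|^2+\|\db^*\theta\|^2\bigr),\\
M_\eps=\int\bigl(4\Phi_{jk}\zeta_j\bar\zeta_k+\Phi_{jk}\Phi_{jk}|F|^2\bigr)e^{-\varphi-\Phi}.
\end{gather*}
Test forms are dense in $\operatorname{Dom}\db\cap\operatorname{Dom}\db^*$ for the graph norm \cite[Lemma 4.1.3]{Ho}. The form $\db(aF)$ is closed and square integrable. Projecting $\theta$ onto $\ker\db$, we get $|\langle\db(aF),\theta\rangle|^2\le M_\eps\|\db^*\theta\|^2$ on $\operatorname{Dom}\db^*$. By Hahn--Banach there is $u$ with $\db u=\db(aF)$ and $\|u\|^2\le M_\eps$. Thus $G_\eps=aF-u$ is entire and $\|aF-G_\eps\|^2\le M_\eps$.

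Let $\eps\to0$. Then $e^{-\varphi}$ increases to $|F|^{p-2}$. Also $|D_kF|\le|\partial_kF|$, and $D_kF\to\frac p2\partial_kF$ almost everywhere. By \eqref{levi} and dominated convergence, $M_\eps$ tends to
\[
M=\int_{\C^d}\Phi_{jk}\bigl(\Phi_j\Phi_k\rho-2i\Phi_j\db_k\rho+2i\Phi_k\partial_j\rho+4\partial_j\db_k\rho+\Phi_{jk}\rho\bigr)m .
\]
All terms are integrable by \eqref{levi}, which also justifies the integrations by parts below. Integrating first in $x$, with $\psi=\psi_F$, gives
\begin{align*}
M&=\int\Phi_{jk}\bigl(\Phi_j\Phi_k\psi+2\Phi_j\psi_k+\psi_{jk}+\Phi_{jk}\psi\bigr)m\,dy\\
&=\int m^2\Phi_{jk}\Bigl(\frac\psi m\Bigr)_{jk}dy=\int\frac\psi m\,(m^2\Phi_{jk})_{jk}\,dy .
\end{align*}
By \eqref{aid}, $(m^2\Phi_{jk})_k=-m^2a_j$ and $(m^2a_j)_j=m^2\dot a$. So $M$ is the right side of \eqref{key}.

The functions $G_\eps$ are bounded in $L^2_{\rm loc}$. A subsequence converges locally uniformly to an entire $G$, and Fatou's lemma gives \eqref{key}. Since $a$ is bounded, $\int|G|^2|F|^{p-2}m<\infty$. H\"older's inequality then gives $G\in\cA$.
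\end{proof}

\begin{lem}\label{lem:convex}
Let $\ell\ne0$ be a bounded linear functional on $\cA$, and let $H(T)$ be its norm with respect to $\|\cdot\|_{(T)}$. Then $\log H$ is convex on $[0,\infty)$.
\end{lem}

\begin{proof}
The function $\log H$ is Lipschitz. Fix $T>0$ and choose $F$ with $\|F\|_{(T)}=1$ and $\ell(F)=H(T)$. Let $G$ be given by Lemma \ref{lem:H}. Put $d\omega=|F|^pm_T\,dx\,dy$, a probability measure, and $g=G/F\in L^2(\omega)$. For small $\tau\in\C$ set
\[
N(\tau)=\|F-\tau G/p\|^p_{(T+\Re\tau)}=\int|1-\tau g/p|^p\,\frac{m_{T+\Re\tau}}{m_T}\,d\omega .
\]
As $p\le2$, we have $\bigl||1+w|^p-1-p\Re w\bigr|\le C|w|^2$ for all $w\in\C$. By dominated convergence the expansion
\[
|1-\tau g/p|^p=1-\Re(\tau g)+\tfrac14|\tau g|^2+\tfrac{p-2}{4p}\Re(\tau^2g^2)+o(|\tau|^2)
\]
holds in $L^1(\omega)$. Moreover $m_{T+s}/m_T=1+sa+\frac12s^2(a^2+\dot a)+O(s^3)$ uniformly. Averaging over $|\tau|=r$ and using \eqref{key}, we find
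\[
\frac1{2\pi}\int_0^{2\pi}N(re^{i\theta})\,d\theta=1+\frac{r^2}4\int\bigl(|a-g|^2+\dot a\bigr)d\omega+o(r^2)\le1+o(r^2).
\]
Now
\[
\log H(T+\Re\tau)\ge\log|\ell(F)-\tau\ell(G)/p|-\tfrac1p\log N(\tau),
\]
and the first term on the right is subharmonic. By Jensen's inequality,
\[
\frac1{2\pi}\int_0^{2\pi}\log H(T+r\cos\theta)\,d\theta\ge\log H(T)-o(r^2).
\]
So for $\eps>0$ and any affine function $l$, the function $\log H(T)+\eps T^2+l(T)$ has no interior local maximum. This implies convexity.
\end{proof}

\begin{lem}\label{lem:pair}
Let $f\in X^q_1$ have compact spectrum, and let $F$ be a Schwartz function with compact spectrum. Then for $T>0$,
\[
\Bigl|\int_{\R^d}fF\,dx\Bigr|\le e^{-pT}\|f\|_q\Bigl(\int\psi_Fh_T\,dy\Bigr)^{1/p}.
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:convex} to $\ell(F)=\int fF\,dx$ on $\cA$, assuming as we may that $\ell\ne0$. By \eqref{trace}, $H(0)\le\|f\|_q$.

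We next estimate $H(T)$ for $T\ge1$, allowing constants to depend on everything except $T$ and $F\in\cA$. Fix $\eta>0$. A partition of unity on $-\operatorname{supp}\hat f$ writes $\ell(F)$ as a finite sum of terms $\int f\,\chi(D)F$. Here $\chi\in C_c^\infty$ is supported in $\{\xi\cdot e>1-\eta\}$ for some unit vector $e$.

Take $y=-2pTe$. By Cauchy's theorem, $\chi(D)F$ is obtained by applying the multiplier $\chi(\xi)e^{y\cdot\xi}$ to $F(\cdot+iy)$. The kernel of this multiplier has $L^1$ norm at most $CT^Ce^{-2p(1-\eta)T}$. On the unit ball about $y$ we have $m_T\ge cT^{-d/2}e^{-p^2T}$, so \eqref{mean} gives
\[
\|F(\cdot+iy)\|_p\le CT^Ce^{pT}\|F\|_{(T)} .
\]
Thus $H(T)\le CT^Ce^{-p(1-2\eta)T}$. Since $\eta$ is arbitrary, $\limsup_{T\to\infty}T^{-1}\log H(T)\le-p$. Convexity now gives
\[
H(T)\le e^{-pT}H(0)\le e^{-pT}\|f\|_q\qquad\text{for all }T\ge0 .
\]

For $F$ as in the statement, $\psi_F(y)\le Ce^{C|y|}$. Hence $F\in\cA$ for large $L$, and $\int\psi_Fm_T\to\int\psi_Fh_T$ as $L\to\infty$.
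\end{proof}

Optimality will follow from the next lemma, where $q=\infty$ is allowed.

\begin{lem}\label{lem:ball}
Let $2\le q\le\infty$ and $0<\eta<1$. There are numbers $\eps_d\to0$ with the following property. For every radial $f_0\in L^q(\R^d)$ supported in $\{|x|\le(1-\eta)d/p\}$, there is $f\in X^q_1$ with $\|f-f_0\|_q\le\eps_d\|f_0\|_q$.
\end{lem}

\begin{proof}
It suffices to show that $|\int f_0F|\le\eps_d\|f_0\|_q\|F\|_p$ for Schwartz functions $F$ with spectrum in the unit ball. Hahn--Banach then represents this functional by some $g$ with $\|g\|_q\le\eps_d\|f_0\|_q$, and we take $f=f_0-g$.

By averaging over rotations we may assume $F(x)=u(|x|)$, where $u(r)=F(re_1)$. Normalize $\int_0^\infty|u|^pr^{d-1}dr=1$. Let $n=\lfloor(d-1)/p\rfloor$ and $U(r)=r^nu(r)$. This is a Schwartz function with spectrum in $[-1,1]$, vanishing to order $n$ at $0$.

Put $M=\|U\|_\infty$. We have $\int_{|r|\ge1}|U|^p\le2$. On $[-1,1]$, Taylor's formula and Bernstein's inequality give $|U|\le M/n!$. Since $M\le C\|U\|_p$, it follows that $M\le C$ for large $d$. Also $|U(z)|\le Me^{|\Im z|}$.

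The map $z=2nw/(1+w^2)$ takes the unit disc onto $\C\setminus\{x\in\R:|x|\ge n\}$. On that domain
\[
\sqrt{n^2-z^2}=n\,\frac{1-w^2}{1+w^2},\qquad\Re\sqrt{n^2-z^2}\ge|\Im z| .
\]
The Schwarz lemma therefore gives $|U(z)e^{-\sqrt{n^2-z^2}}|\le M|w|^n$. With $w=e^{-s}$ this reads
\[
|U(n/\cosh s)|\le Me^{-n(s-\tanh s)} .
\]
For large $d$ we have $(1-\eta)d/p\le(1-\eta/2)n$. On $0\le r\le(1-\eta)d/p$ we thus get
\[
|u|^pr^{d-1}\le(1+r)^p|U|^p\le Cd^pe^{-c(\eta)d},
\]
and H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{sub}, scaling and density, it suffices to prove \eqref{main} for $\alpha=2$, $\sigma=1$ and $f$ with compact spectrum. Let $\phi$ be a Schwartz function with compact spectrum. Put $F=e^{t\Delta}\phi$ and $\psi(t,y)=\psi_F(y)$, and let
\[
J(t,y)=\int|F|^{p-2}|\partial F|^2(x+iy)\,dx .
\]
Applying \eqref{diss} to $F(\cdot+iy)$ gives $\partial_t\psi\le-p(p-1)J$, while \eqref{levi} gives $\Delta_y\psi=p^2J$. Since $p^2/q=p(p-1)$, we have $\partial_t\psi+\frac1q\Delta_y\psi\le0$. The function $\psi$ grows at most exponentially in $y$. So $\int\psi(t,y)h_{t/q}(y)\,dy$ is nonincreasing in $t$, and is at most $\|\phi\|_p^p$. Lemma \ref{lem:pair} with $T=t/q$ gives
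\[
\Bigl|\int(e^{t\Delta}f)\,\phi\,dx\Bigr|\le e^{-pt/q}\|f\|_q\|\phi\|_p .
\]
As $p/q=1/(q-1)$, this proves \eqref{main}.

For optimality, fix $0<\eta<1$ and put
\[
R=\frac{(1-\eta)d}p,\qquad b=\frac{d-1}q,\qquad\mu=\frac1{(q-1)(1-\eta)^2}.
\]
Let $f_0=r^{-b}w(r-R)$, where $r=|x|$ and $w\in C_c^\infty(-\infty,0)$. Up to the area of the sphere, the $L^q(\R^d)$ norm of $r^{-b}g(r)$ is the $L^q(dr)$ norm of $g$. We compute
\[
\Delta f_0=r^{-b}\Bigl(w''+\frac{d-1-2b}r\,w'+\frac{b(b+2-d)}{r^2}\,w\Bigr).
\]
As $d\to\infty$, on the support of $f_0$ the coefficient of $w'$ stays bounded and that of $w$ tends to $-\mu$. Choose $w$ with $\|w'\|_q$ and $\|w''\|_q$ small compared with $\|w\|_q$. Then $\|(\Delta+\mu)f_0\|_q\le\eta\mu\|f_0\|_q$ for large $d$.

Duhamel's formula gives $\|e^{s\Delta}f_0-e^{-\mu s}f_0\|_q\le\eta\|f_0\|_q$ for all $s\ge0$. For the function $f$ of Lemma \ref{lem:ball}, \eqref{sub} then yields
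\[
(1+\eps_d)\,e^{-\lambda(d,\alpha,q)}\ge e^{-\mu^{\alpha/2}}-\eta-\eps_d .
\]
Let $d\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Lower bounds depending on the dimension}

\begin{lem}\label{lem:large}
If $1\le q\le\infty$, $f\in X^q_1$ and $t\ge2d$, then $\|e^{t\Delta}f\|_q\le e^{-2t/5}\|f\|_q$.
\end{lem}

\begin{proof}
Let $\|f\|_q=\|g\|_p=1$ and $\phi(z)=z^{-d/2}\int g\,e^{z\Delta}f$. Since $\|h_z\|_1=(|z|/\Re z)^{d/2}$, we have $|\phi|\le s^{-d/2}$ on $\Re z\ge s:=d/2$.

Cutting off the multiplier smoothly inside the unit ball shows that $\phi(t)=O(e^{-ct})$ as $t\to\infty$, for each $c<1$. Apply the Phragm\'en--Lindel\"of principle to $\phi(z)e^{c(z-s)}$, first in the two quadrants and then in the half-plane $\Re z\ge s$. Letting $c\to1$, we get $|\phi(t)|\le s^{-d/2}e^{s-t}$. Hence
\[
\|e^{t\Delta}f\|_q\le(2et/d)^{d/2}e^{-t}.
\]
Finally, $(1+\log x)/x\le3/5$ for $x=2t/d\ge4$.
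\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $f\in X^q_1$. By \eqref{sub} and Lemma \ref{lem:large},
\[
\|e^{-t|\nabla|^\alpha}f\|_q\le\bigl(1-\tfrac12\nu_t[2d,\infty)\bigr)\|f\|_q .
\]
As $t\to0$, the quantity $t^{-1}\nu_t[S,\infty)$ tends to $S^{-\alpha/2}/\Gamma(1-\alpha/2)$, the tail of the L\'evy measure. Iterating the bound with time step $t/n$ and letting $n\to\infty$ gives the first assertion.

For the second, let $f_0$ be the indicator of $\{|x|\le d/2\}$ and let $S=d/32$. By Chebyshev's inequality, $e^{s\Delta}f_0(0)\ge3/4$ for $s\le S$. Also
\[
\nu_t(S,\infty)\le2\int(1-e^{-s/S})\,d\nu_t\le2tS^{-\alpha/2}.
\]
Thus $e^{-t|\nabla|^\alpha}f_0(0)\ge9/16$ for $t=S^{\alpha/2}/8$. For large $d$, Lemma \ref{lem:ball} gives a nonzero $f\in X_1^\infty$ with $\|e^{-t|\nabla|^\alpha}f\|_\infty\ge\frac12\|f\|_\infty$. For bounded $d$, plane waves give $\lambda\le1$.
\end{proof}

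\begin{proof}[Proof of the lower bound in Theorem \ref{thm2}(i)]
By \eqref{sub} we may take $\alpha=2$. Write $\beta=\beta_q$, and let $f\in X^q_1$ have compact spectrum. By \cite{LP}, $e^{z\Delta}$ is a contraction on $L^q$ for
\[
|\arg z|\le\arccos(2/q-1)=(1-\beta)\pi/2 .
\]
Put $z=2d\,w^{1-\beta}$ with $\Re w>0$. The subharmonic function $\log(\|e^{z\Delta}f\|_q/\|f\|_q)$ is nonpositive. By Lemma \ref{lem:large} it is at most $-4d/5$ on the slit $w\in[1,\infty)$. The harmonic measure of this slit at $w=1/d$ is $\frac2\pi\arcsin(1/d)\ge2/(\pi d)$. So for $t_0=2d^\beta$,
\[
\|e^{t_0\Delta}f\|_q\le e^{-8/(5\pi)}\|f\|_q\le\tfrac23\|f\|_q .
\]

Cauchy--Schwarz gives $|\nabla e^{s\Delta}g|^2\le(2s)^{-1}e^{s\Delta}|g|^2$. Since $p>2$, this implies $\|\nabla e^{s\Delta}g\|_p\le(2s)^{-1/2}\|g\|_p$. By duality $\|\Delta e^{s\Delta}f\|_q\le(2s)^{-1/2}\|\nabla f\|_q$. Integrating in $s$, we get
\[
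\tfrac13\|f\|_q\le\|f-e^{t_0\Delta}f\|_q\le\sqrt{2t_0}\,\|\nabla f\|_q .
\]
By H\"older's inequality,
\[
\|f\|_q^2\le36d^\beta\|\nabla f\|_q^2\le36d^\beta\|f\|_q^{2-q}\int|f|^{q-2}|\nabla f|^2dx .
\]
Together with \eqref{diss}, this is \eqref{bern} with the constant $(q-1)d^{-\beta}/36$. Apply it to $e^{t\Delta}f$ and integrate in $t$.
\end{proof}

\subsection{The examples for $q<2$}
From now on $1<q<2$, so that $p>2$. Let $\mathcal L=-\partial_r^2+\frac14$ on $L^2(\R)$.

\begin{lem}\label{lem:line}
Let $I\subset(\frac14,\infty)$ be a nonempty open interval and let $\Pi=\mathbf 1_I(\mathcal L)$. For every real $b\in C_c^\infty(\R)$ and $\eps>0$ there is a real $c\in C_c^\infty(\R)$ with
\[
\|b-c\|_{L^q(e^{-r}dr)}<\eps,\qquad\|(1-\Pi)(e^{-r/2}c)\|_{L^2(dr)}<\eps .
\]
\end{lem}

\begin{proof}
We show that the pairs $(c,(1-\Pi)(e^{-r/2}c))$ are dense in the real Banach space $L^q(e^{-r}dr)\times(1-\Pi)L^2$. Suppose that $(F,V)\in L^p(e^{-r}dr)\times(1-\Pi)L^2$ annihilates them. Then $V=-e^{-r/2}F$, so $e^{\kappa r}V\in L^p(dr)$ with $\kappa=\frac12-\frac1p>0$.

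H\"older's inequality on $r>0$ gives $e^{yr}V\in L^2$ for $0\le y\le\kappa/2$. Hence $\hat V$ is the $L^2$ boundary value of a function holomorphic in the strip $0<\Im\xi<\kappa/2$. Since $\Pi V=0$, this boundary value vanishes on an interval. By reflection $V=0$, and therefore $F=0$.
\end{proof}

\begin{lem}\label{lem:w}
There is an absolute constant $C_0$ with the following property. For every $0<\eps<1$ there are $K\ge1/\eps$ and real smooth functions $w,\tilde w$ on some torus such that
\[
\E w=0,\quad\E w^2=1,\quad\E w^4\le C_0,\quad\cE(w)\le\eps K,\quad\|w-\tilde w\|_q\le\eps,
\]
and every frequency $k$ of $\tilde w$ has entries in $\{-1,0,1\}$ and satisfies $K\le|k|^2\le(1+\eps)K$.
\end{lem}

\begin{proof}
Fix once and for all a real $b\in C_c^\infty(\R)$ with $\int b^2e^{-r}dr=1$. Let $\Lambda>1$ be large and $\eps'>0$ small. Take $c$ from Lemma \ref{lem:line}, with $I=(\Lambda,(1+\eps)\Lambda)$ and accuracy $\eps'$.

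\emph{Step 1: the Gaussian tail.} Let $\mathfrak g$ be the standard Gaussian measure on $\R$. Let $\mathcal N=-\partial_s^2+s\partial_s$, whose eigenfunction with eigenvalue $k$ is the monic Hermite polynomial $\mathrm{He}_k$. For large $a>0$ put
\[
n=\lceil\sqrt{2\pi}\,ae^{a^2/2}\rceil,\qquad s=a+r/a,\qquad b_a(s)=b(r),\qquad c_a(s)=c(r).
\]
Up to a constant factor tending to $1$ as $a\to\infty$, the measure $n\,d\mathfrak g(s)$ equals $e^{-V_a}dr$, where $V_a=r+r^2/(2a^2)$. Conjugation by $e^{-V_a/2}$ turns $\mathcal N/a^2$ into
\[
\mathcal L_a=-\partial_r^2+\tfrac14(1+r/a^2)^2-\tfrac1{2a^2}\qquad\text{on }L^2(dr).
\]
These operators converge to $\mathcal L$ on the common core $C_c^\infty$, and $\mathcal L$ has no eigenvalues. Hence $\mathbf 1_I(\mathcal L_a)\to\Pi$ strongly \cite[Theorems VIII.24 and VIII.25]{RS}. Put $K=\Lambda a^2$ and
\[
P=\mathbf 1_I(\mathcal N/a^2)c_a=\sum_{K<k<(1+\eps)K}p_k\mathrm{He}_k .
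\]
For large $a$ we obtain
\begin{equation}\label{gauss}
n^{1/q}\|b_a-c_a\|_{L^q(\mathfrak g)}<\eps',\qquad n^{1/2}\|c_a-P\|_{L^2(\mathfrak g)}<\eps' .
\end{equation}
Moreover $n\int b_a^2\,d\mathfrak g\to1$ and $n(\int b_a\,d\mathfrak g)^2\to0$, while $n\int b_a^4\,d\mathfrak g\le C$ and $n\int(b_a')^2d\mathfrak g\le Ca^2$ with $C$ absolute. Fix such an $a$.

\emph{Step 2: the torus.} On $\T^m$ let $X_j=\sqrt{2/m}\,\cos x_j$ and $S=\sum_jX_j$. Let $e_k$ be the elementary symmetric polynomials of the $X_j$. By Newton's identities, $k!\,e_k$ is a fixed polynomial in the power sums $\sum_jX_j^l$. As $m\to\infty$, the first power sum $S$ stays bounded in every $L^s$, $s<\infty$. In these spaces the second tends to $1$ and the others tend to $0$. Substituting these limits turns the generating function of the $e_k$ into $e^{zS-z^2/2}$. Thus $k!\,e_k-\mathrm{He}_k(S)\to0$ in $L^2$.

Put $W=\sum p_kk!\,e_k$. Its frequencies are of the required kind, and $\E W=0$. By \eqref{gauss} and the central limit theorem, for large $m$,
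\[
n^{1/q}\|b_a(S)-c_a(S)\|_q<\eps',\qquad n^{1/2}\|c_a(S)-W\|_2<\eps' .
\]
The moment bounds of Step 1 persist as well, and $|\nabla S|^2\le2$.

\emph{Step 3: independent copies.} On $(\T^m)^n$ define
\[
w=\sum_{i=1}^n\bigl(b_a(S(x^{(i)}))-\E b_a(S)\bigr),\qquad\tilde w=\sum_{i=1}^nW(x^{(i)}).
\]
Then $\E w^2$ is as close to $1$ as we wish, $\E w^4\le C$, and $\cE(w)\le Ca^2=CK/\Lambda$.

The difference $w-\tilde w$ is the sum of $n$ centered independent copies of $b_a(S)-c_a(S)$ and $n$ centered independent copies of $c_a(S)-W$. The second sum has $L^2$ norm at most $\eps'$. For the first we use the von Bahr--Esseen inequality \cite{vBE}: $\E|\sum Y_i|^q\le2\sum\E|Y_i|^q$ for independent centered $Y_i$. It bounds the $L^q$ norm by $4\eps'$. With $\Lambda$ large and $\eps'$ small, dividing $w$ and $\tilde w$ by $\|w\|_2$ proves the lemma.
\end{proof}

If $\|u\|_2=1$ on a torus, then $(1-e^{-s})^2\le s$ and Jensen's inequality give
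\begin{equation}\label{slow}
\|u-e^{-t|\nabla|^\alpha}u\|_q^2\le\|u-e^{-t|\nabla|^\alpha}u\|_2^2\le t\,\cE(u)^{\alpha/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
The function $w$ of Lemma \ref{lem:w} satisfies $\|w\|_q\ge\|w\|_1\ge c_0:=C_0^{-1/2}$. We may decrease $\eps$, so assume $\eps\le c_0/10$. For $t=\frac1{16}c_0^2(\eps K)^{-\alpha/2}$, \eqref{slow} gives
\begin{equation}\label{half}
\|e^{-t|\nabla|^\alpha}\tilde w\|_q\ge\|\tilde w\|_q-2\eps-c_0/4\ge\tfrac12\|\tilde w\|_q>0 .
\end{equation}
Note that $tK^{\alpha/2}\to\infty$ as $\eps\to0$. Apply \eqref{transfer} with real $\phi$, and dilate so that frequencies are multiplied by $(1+\eps/4)K^{-1/2}$. For small $\delta$ the spectrum lies in the required annulus. Since the $L^q$ norm is nonincreasing along the flow, the claim follows once $\eps$ is small in terms of $T$.
\end{proof}

To iterate the construction we need unimodular examples. Call a smooth function $u$ on a torus \emph{admissible} if $|u|=1$ and $e^{-ix_1}u$ does not depend on $x_1$. Such a $u$ is uniformly distributed on the unit circle and is independent of $|\nabla u|$.

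\begin{lem}\label{lem:u}
There are $n\ge2$, an admissible $u$ on $\T^n$, a number $K\ge4\cE(u)$, and a trigonometric polynomial $v$ with $\|u-v\|_q\le1/32$, whose frequencies lie in $\{k\in\{-1,0,1\}^n:|k|^2\ge K\}$.
\end{lem}

\begin{proof}
Let $M$ be a large integer and $\eta=\sqrt{10/M}$. Let $(w_l,\tilde w_l)$, $l\le M$, be copies of the pair in Lemma \ref{lem:w}, in disjoint sets of variables not containing $x_1$. Put
\[
u=e^{ix_1}\prod_le^{i\eta w_l},\qquad v=e^{ix_1}e^{-5}\Bigl(\prod_l(1+i\eta\tilde w_l)-1\Bigr).
\]
Since $e^{is}(1-is)=1+s^2/2+O(|s|^3)$ on $\R$, independence gives
\begin{multline*}
\Bigl\|\prod_le^{i\eta w_l}-e^{-5}\prod_l(1+i\eta w_l)\Bigr\|_2^2\\
=1-2e^{-5}\Re\bigl(1+\tfrac12\eta^2+O(\eta^3)\bigr)^M+e^{-10}(1+\eta^2)^M .
\end{multline*}
The implied constant depends only on $C_0$, so the right side tends to $0$ as $M\to\infty$, uniformly in $\eps$. Fix $M$ for which it is below $10^{-4}$.

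By telescoping and independence, replacing each $w_l$ by $\tilde w_l$ in the second product costs at most $C(M)\eps$ in $L^q$. For small $\eps$ we get
\[
\|u-v\|_q\le10^{-2}+e^{-5}+C(M)\eps\le1/32,\qquad\cE(u)=1+10\,\cE(w)\le11\eps K\le K/4 .
\]
The frequencies of $v$ are as claimed.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm2}(i)]
Fix $n,u,v,K$ from Lemma \ref{lem:u}, and choose an integer $\ell\ge1$ with
\[
n2^n(17/64)^{\ell/2}\sum_k|\hat v(k)|\le1/32 .
\]
Put $D=n\ell$. By induction on $h\ge0$ we construct an admissible $u_h$ and a smooth $v_h$ on $\T^{D^h}$ such that
\[
\|u_h-v_h\|_q\le\tfrac1{16},\qquad\hat v_h(k)=0\ \text{ for }|k|^2<K_h:=2^h\cE(u_h).
\]
Start with $u_0=v_0=e^{ix_1}$.

Given $u_h$ and $v_h$, we first reduce the error. Expand the tensor power
\[
U=u_h^{\otimes\ell}=\bigl(v_h+(u_h-v_h)\bigr)^{\otimes\ell},
\]
and let $V$ be the sum of the terms with at least $\ell/2$ factors $v_h$. The frequencies of $V$ satisfy $|k|^2\ge\ell K_h/2$. Norms multiply under tensor products, so
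\[
\|U-V\|_q\le2^\ell\bigl(\tfrac1{16}\cdot\tfrac{17}{16}\bigr)^{\ell/2}=(17/64)^{\ell/2}.
\]
The function $U$ is admissible, and $\cE(U)=\ell\,\cE(u_h)$.

Now take $n$ copies $(U_j,V_j)$ in disjoint sets of variables, and write $U_j=e^{i\chi_j}$ with $\chi_j$ taking values in $\T$. Define
\[
u_{h+1}=u(\chi_1,\dots,\chi_n),\qquad v_{h+1}=\sum_k\hat v(k)\prod_{k_j=1}V_j\prod_{k_j=-1}\overline{V_j}.
\]
The function $u_{h+1}$ is admissible. The $\chi_j$ are independent and uniform, so $\|u_{h+1}-v(\chi)\|_q\le1/32$. Telescoping, with $\|V\|_q\le2$ and our choice of $\ell$, gives $\|v(\chi)-v_{h+1}\|_q\le1/32$.

Next, $|\nabla u_{h+1}|^2=\sum_j|(\partial u/\partial x_j)(\chi)|^2|\nabla U_j|^2$, and $|\nabla U_j|$ is independent of $\chi$. Hence $\cE(u_{h+1})=\cE(u)\,\ell\,\cE(u_h)$. Each term of $v_{h+1}$ has at least $K$ factors, so its frequencies satisfy
\[
|k|^2\ge K\ell K_h/2\ge2\,\cE(u)\,\ell K_h=2^{h+1}\cE(u_{h+1}).
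\]
This completes the induction.

Given $d$, choose $h$ with $D^h\le d<D^{h+1}$, and regard $v_h$ as a function on $\T^d$. For $t=\frac1{16}\cE(u_h)^{-\alpha/2}$, \eqref{slow} gives
\[
\|e^{-t|\nabla|^\alpha}v_h\|_q\ge1-\tfrac14-\tfrac1{16}\ge\tfrac{11}{17}\|v_h\|_q\ge e^{-1/2}\|v_h\|_q .
\]
Since \eqref{heat} holds on $\T^d$, we obtain $\lambda K_h^{\alpha/2}t\le1/2$. That is,
\[
\lambda(d,\alpha,q)\le8\cdot2^{-h\alpha/2}\le16\,d^{-\alpha\gamma_q/2},\qquad\gamma_q=\frac{\log2}{\log D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
If $f$ and $|\nabla|^\alpha f$ lie in $L^q$, the map $t\mapsto e^{-t|\nabla|^\alpha}f$ is right differentiable in $L^q$ at $t=0$. The functional $\|\cdot\|_q^q$ is Fr\'echet differentiable for $1<q<\infty$. So \eqref{heat} implies \eqref{bern}. Conversely, applying \eqref{bern} along the flow gives \eqref{heat} with the same constant. Corollary \ref{cor1} now follows from Theorems \ref{thm1} and \ref{thm2}. Corollary \ref{cor2} follows from \eqref{transfer} and the same differentiation.
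\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Repeat the proof of Lemma \ref{lem:w} on $\{-1,1\}^m$, with $X_j=x_j/\sqrt m$. Then $e_k$ has Walsh degree exactly $k$. The energy is now $\cE(g)=\sum_j\|g-g^{(j)}\|_2^2/4$, where $g^{(j)}$ is $g$ with the $j$-th sign flipped. It equals $\sum_A|A|\,|\hat g(A)|^2$ in terms of the Walsh coefficients. We have
\[
\cE(b_a(S))\le\E\sup_{|s-S|\le2/\sqrt m}|b_a'(s)|^2\longrightarrow\int(b_a')^2d\mathfrak g\qquad(m\to\infty),
\]
so the energy bound persists. The other steps are unchanged.

Thus $\tilde w$ lies in the $k$-th tail space with $k=\lceil K\rceil$, and $\|w-Q_tw\|_2^2\le t\,\cE(w)$. As in \eqref{half}, $\|Q_t\tilde w\|_q\ge\frac12\|\tilde w\|_q>0$ for $t\le c_0^2/(16\eps K)$. For small $\eps$ this range contains $T/k$.
\end{proof}

\end{document}
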